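# Jörgens' conjecture on essential self-adjointness: a complete resolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jörgens conjectured in 1971 that a semibounded, essentially self-adjoint Schrödinger operator stays essentially self-adjoint when its potential is increased. We determine all open sets $\Omega\subset\mathbb R^n$ on which this is true: it holds exactly when $n=1$, or when $\Omega=\mathbb R^n$ and $n\le4$. On $\mathbb R^3\setminus\{0\}$, a repulsive Coulomb potential of arbitrarily small charge can destroy essential self-adjointness. For smooth potentials on a Riemannian manifold of dimension at least two, the conjecture holds if and only if the manifold is complete.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be open and nonempty. For real $V\in L^2_{\rm loc}(\Omega)$, let $H_V=-\Delta+V$ with domain $C_c^\infty(\Omega)$. We abbreviate "essentially self-adjoint" to e.s.a. Jörgens' conjecture is the following statement.

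> **(J)** If $V,W\in L^2_{\rm loc}(\Omega)$, $V\le W$, and $H_V$ is bounded below and e.s.a., then $H_W$ is e.s.a.

Simon gives its history in his survey of Kato's work, where it is one of two open conjectures singled out [S2, Conjecture 20.1].

### Previous results

* In dimension one, (J) follows from the limit-point comparison theorem of Kurss [Ku].
* On $\mathbb R^n$, a semibounded $H_V$ is automatically e.s.a. if $V$ is locally regular enough (Povzner, Wienholtz [Wi], Simader [Sd]). This gives (J) on $\mathbb R^n$ for $n\le3$. For complete manifolds see [BMS].
* Kato [Kat] proved the case $V=0$ on $\mathbb R^n$. The Kalf–Walter–Schmincke–Simon theorem [S1] is the case $V=-\frac{n(n-4)}{4|x|^2}$ on $\mathbb R^n\setminus\{0\}$.
* Cycon [Cy] and Kappeler [Kap] proved stability under positive perturbations with additional hypotheses. In [Kap], $W-V$ is $H_V$-bounded with an arbitrary relative bound. See [Mi] and its references for versions on graphs and manifolds.

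To our knowledge, no counterexample was known, and (J) was undecided on $\mathbb R^n$ for $n\ge4$ and on proper open subsets of $\mathbb R^n$ for $n\ge2$.

### New results

**Theorem 1.** *Statement (J) holds on $\Omega$ if and only if either $n=1$, or $\Omega=\mathbb R^n$ and $n\le4$. If $n\ge2$ and $\Omega\ne\mathbb R^n$, it fails for some $V,W\in C^\infty(\Omega)$.*

**Theorem 2.** *Let $n\ge2$, $\Omega=\mathbb R^n\setminus\{0\}$ and $\alpha,Z>0$. The following are equivalent.*

1. *There is $V\in C^\infty(\Omega)$ such that $H_V$ is nonnegative and e.s.a., but $H_V+Z|x|^{-\alpha}$ is not e.s.a.*
2. *Either $\alpha<2$, or $\alpha=2$ and $Z<1$.*

*For fixed $\alpha<2$, one $V$ serves for all $Z>0$. If also $n\ge3$ and $\tau>0$, this $V$ can be chosen with $|V|\le C(1+|x|^{-2-\tau})$.*

**Theorem 3.** *On a connected Riemannian manifold without boundary, of dimension at least two, (J) holds for all smooth $V,W$ if and only if the manifold is complete.*

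All the counterexamples are new, as is the positive result on $\mathbb R^4$. The other positive statements are known, and we include their short proofs.

A manifold is *$L^2$-positivity preserving* if $w\in L^2$ and $(-\Delta+1)w\ge0$ in distributions imply $w\ge0$. This property implies that $\Delta$ is e.s.a. [BMS]. Bisterzo, Lincastri and Veronelli [BLV] prove the converse under an additional density hypothesis. That hypothesis cannot be dropped.

**Corollary 4.** *In every dimension $d\ge3$ there is a Riemannian manifold whose Laplace–Beltrami operator is e.s.a. but which is not $L^2$-positivity preserving.*

### Method

We start from the idea of Prandi, Rizzi and Seri [PRS] that a measure alone can confine a quantum particle. The measure acts as an effective potential, and confinement follows from a Hardy inequality and an Agmon-type estimate.

We use this correspondence to construct potentials. If $\omega=h^2\,\mathrm{vol}$ with $h>0$ smooth, then $f\mapsto hf$ is unitary from $L^2(\omega)$ to $L^2(\mathrm{vol})$ and preserves $C_c^\infty$. It transforms the nonnegative operator $-\Delta_\omega=-h^{-2}\operatorname{div}(h^2\nabla\,\cdot\,)$ into $H_V$, where
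$$
V=\Delta h/h=|\nabla\log h|^2+\Delta\log h. \tag{1}
$$
The effective potential of [PRS] is the analogue of (1) in the direction normal to the boundary.

A criterion that uses only lower bounds on the quadratic form is monotone in $V$, so it cannot produce a counterexample. We instead make $\omega$ very heavy on many tiny balls, called traps, each with mass comparable to its capacity. A solution of $\Delta_\omega f=f$ must fill the traps, and this forces a Hardy-type bound on every $L^2$ solution. A potential that is large on the traps empties them, and an $L^2$ solution appears. The capacitary functions used below come from the homogenization of perforated domains [CM, MK].

## 2. Preliminaries

The operators are real, so we work with real functions. A symmetric operator $H\ge1$ is e.s.a. if and only if $\ker H^*=0$ [RS, Theorem X.26]. For our operators, $\ker H^*$ consists of the distributional $L^2$ solutions of $Hu=0$. Adding a bounded potential does not affect essential self-adjointness.

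The next lemma is the standard Wienholtz–Agmon argument; compare [Wi, NN, PRS].

**Lemma 5.** *Assume that $W\in L^\infty_{\rm loc}$, or that $n\le4$ and $W\in L^2_{\rm loc}$. Let $u\in L^2\cap H^1_{\rm loc}$ solve $(-\Delta+W)u=0$. Then $u=0$ in each of the following cases.*

*(a) The underlying manifold is complete and $H_W\ge1$.*

*(b) It is an open set $\Omega\subsetneq\mathbb R^n$ and $H_W\ge1+\delta^{-2}$ as forms, where $\delta=\operatorname{dist}(\cdot,\partial\Omega)$.*

*Proof.* The form of $H_W$ is continuous on $H^1$ functions supported in a fixed compact set. For compactly supported Lipschitz $F$, testing the equation with $F^2u$ gives
$$
\int\big(|\nabla(Fu)|^2+WF^2u^2\big)=\int|\nabla F|^2u^2 .
$$
Let $\chi_k=\min\{1,(2-d(o,\cdot)/k)_+\}$, where $o$ is a fixed point and $d$ is the Riemannian distance in (a) and the Euclidean distance in (b). For (a), take $F=\chi_k$ and let $k\to\infty$.

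For (b), take $F=\chi_kF_s$, where $F_s=\min\{1,\delta,2(\delta-s)_+\}$. We have $|\nabla F_s|^2\le\delta^{-2}F_s^2+4\cdot 1_{\{\delta<2s\}}$. Letting $k\to\infty$ gives $\int F_s^2u^2\le4\int_{\{\delta<2s\}}u^2$. Now let $s\to0$. ∎

If $W\in L^\infty_{\rm loc}$, every $L^2$ solution is in $H^1_{\rm loc}$. In that case, (a) or (b) implies that $H_W$ is e.s.a.

## 3. Confinement by traps

Let $(M,g)$ be a connected Riemannian manifold of dimension $n\ge2$. Fix a smooth positive measure $\mu$ and a smooth function $\rho\ge1$.

### 3.1. Scales

A *scale* is a $\frac1{20}$-Lipschitz function $\ell:M\to(0,1]$ with the following property. Each $B(x,10\ell(x))$ is a relatively compact normal coordinate ball, and in its normal coordinates $y$, with $d\mu=m(y)\,dy$,
$$
\|(g_{ik}(y))-I\|+\Big|\frac{m(y)}{m(0)}-1\Big|\le\frac{|y|}{20\,\ell(x)} . \tag{2}
$$
A positive locally Lipschitz function $a$ is *slow* if $\ell|\nabla\log a|$ is bounded. A slow function is uniformly comparable to $a(x)$ on $B(x,10\ell(x))$. Every power of $\ell$ is slow.

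Given finitely many smooth positive functions $a$, there is a scale for which each $a$ is slow and each $a\ell^2$ is bounded. Indeed, the requirements other than the Lipschitz bound hold whenever $\ell\le\ell_0$, for a suitable function $\ell_0$ that is locally bounded away from zero. Take $\ell(x)=\inf_z\{\ell_0(z)+d(x,z)/20\}$.

**From now on, $\ell$ is a scale for which $\rho$ is slow and $\rho\ell^2$ is bounded.**

We use the following covering fact. Let $R$ be $\frac1{240}$-Lipschitz with $0<R\le\ell/12$, and choose a maximal disjoint family of balls $B(x_j,R(x_j))$. By maximality, the tripled balls cover $M$. The twelvefold dilates are locally finite and have overlap bounded in terms of $n$. This follows from (2) by comparing volumes, since intersecting dilates have comparable radii.

### 3.2. The measure $\omega$

Fix $\beta\in(0,1]$ and a small $\varepsilon\le1/24$. Put
$$
\eta=\varepsilon\ell^\beta,\qquad R=\eta\ell .
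$$
Choose a maximal disjoint family $B_j=B(x_j,R_j)$, where $R_j=R(x_j)$. Write $\eta_j=\eta(x_j)$ and $B_j^*=B(x_j,3R_j)$. Partition $M$ into Borel sets $D_j$ with $B_j\subset D_j\subset B_j^*$.

We use normal coordinates $y$ at $x_j$, and let $m_j$ be the density of $\mu$ at $y=0$. Set
$$
\kappa_j=\int_{D_j}\rho\,d\mu,\qquad c_j=\kappa_j/m_j .
$$
Then $c_j\asymp\rho(x_j)R_j^n\le C\eta_j^2R_j^{n-2}$, with constants independent of $j$ and $\varepsilon$. Since $n\ge2$, the integral $\int_0^{R_j}s^{1-n}ds$ diverges. So, for small $\varepsilon$, there is a unique $r_j\in(0,R_j/2)$ with
$$
c_j=|S^{n-1}|\Big(\int_{r_j}^{R_j}s^{1-n}\,ds\Big)^{-1}.
$$
In particular $c_j\le Cr_j^{n-2}$. Put $A_j=c_j/r_j^n$. Since $r_j^n\int_{r_j}^{R_j}s^{1-n}ds\le R_j^2\le\varepsilon^2$, we have $A_j\ge1$ for small $\varepsilon$. Fix such an $\varepsilon$. All constants below are independent of $j$.

The $j$th *trap* is $K_j=\{|y|\le r_j\}$. Choose smooth $b_j$ with $0\le b_j\le1$, supported in $K_j$ and equal to $1$ for $|y|\le(1-\eta_j^2)r_j$, such that
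$$
|\partial^kb_j|\le C(\eta_j^2r_j)^{-k},\qquad k=1,2. \tag{3}
$$
Define
$$
p=\exp\Big(\sum_jb_j\log A_j\Big),\qquad\omega=p\,\mu .
$$
The function $p$ is smooth, $p\ge1$, and $p=1$ outside the traps.

Let $\zeta_j$ be the Euclidean capacitary potential of $K_j$ in $B_j$. It equals $1$ on $K_j$, vanishes outside $B_j$, and equals $c_j|S^{n-1}|^{-1}\int_{|y|}^{R_j}s^{1-n}ds$ in between. Its Euclidean energy is $c_j$. From (2), the Poincaré inequality in $H^1_0(B_j)$, and $A_j\mu(K_j)\le C\kappa_j$, we get
$$
\int|\nabla\zeta_j|^2d\mu\le C\kappa_j,\qquad
\int\zeta_j^2\,d\mu\le CR_j^2\kappa_j,\qquad
\int\zeta_j^2\,d\omega\le C\kappa_j. \tag{4}
$$

For smooth $f$, write $\|f\|_j=\|f\|_{L^2(B_j^*,\omega)}$ and
$$
\bar f_j=\frac1{\kappa_j}\int_{D_j}\rho f\,d\mu,\qquad
J_j(f)=\int\langle\nabla\zeta_j,\nabla f\rangle\,d\mu=\int\langle\nabla\zeta_j,\nabla f\rangle\,d\omega .
$$
The last equality holds because $\nabla\zeta_j$ vanishes on the traps.

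**Lemma 6.** *For every smooth $f$,*
$$
\int_{D_j}\rho\,|f-\bar f_j|^2d\mu\le C\eta_j^2\|\nabla f\|_j^2, \tag{5}
$$
$$
|J_j(f)+\kappa_j\bar f_j|\le C\sqrt{\kappa_j}\,\big(\|f\|_j+\eta_j\|\nabla f\|_j\big). \tag{6}
$$

*Proof.* Drop the index $j$. Both inequalities are homogeneous in $\mu$, so we may assume $m_j=1$, that is, $\kappa=c$. Let $S(s)$ be the Euclidean mean of $f$ on $\{|y|=s\}$. The Poincaré and trace inequalities give
$$
\int_{|y|<3R}|f-S(R)|^2dy\le CR^2\|\nabla f\|^2 .
$$
Since $\rho R^2\le C\eta^2$, this proves (5). It also gives $c\,|\bar f-S(R)|\le C\sqrt c\,\eta\|\nabla f\|$.

In polar coordinates, $\int\partial\zeta\cdot\partial f\,dy=c\,(S(r)-S(R))$. By (2) and (4), this differs from $J(f)$ by at most $C\sqrt c\,\eta\|\nabla f\|$. Hence
$$
|J(f)+\kappa\bar f|\le c\,|S(r)|+C\sqrt c\,\eta\|\nabla f\| .
$$

It remains to bound $S(r)$. Put $r'=(1-\eta^2)r$. The shell $\{r'<|y|<r\}$ has volume at most $C\eta^2r^n$, so
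$$
|S(r)-S(r')|\le Cr^{1-n}\int_{r'<|y|<r}|\partial f|\,dy
\le C\eta\,r^{1-n/2}\|\nabla f\|\le Cc^{-1/2}\eta\|\nabla f\| .
$$
On $\{|y|\le r'\}$ we have $p=A$. The trace inequality on this ball therefore gives
$$
|S(r')|\le C(Ar^n)^{-1/2}\big(\|f\|+r\|\nabla f\|\big).
$$
Since $Ar^n=c$ and $r\le\eta$, (6) follows. ∎

Combining (5) and (6),
$$
\int_{D_j}\rho f^2d\mu\le C\Big(\|f\|_j^2+\eta_j^2\|\nabla f\|_j^2+\kappa_j^{-1}J_j(f)^2\Big). \tag{7}
$$
By (4), $J_j(f)^2\le C\kappa_j\|\nabla f\|_j^2$. Summing (7) gives the Hardy inequality
$$
\int\rho\,\varphi^2d\mu\le C\int\big(|\nabla\varphi|^2+\varphi^2\big)d\omega,\qquad\varphi\in C_c^\infty(M). \tag{8}
$$

### 3.3. The traps confine

**Proposition 7.** *Suppose the metric $\rho g$ is complete. Suppose also that $\beta=1$ or $\inf\rho\ell^2>0$. Then $-\Delta_\omega$ is e.s.a. in $L^2(\omega)$.*

*Proof.* Let $f\in L^2(\omega)$ solve $\Delta_\omega f=f$. Then $f$ is smooth, and we must show that $f=0$.

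*Step 1: cutoffs.* Let $\theta_j=\min\{1,(2-2d(x_j,\cdot)/R_j)_+\}$. For a compactly supported Lipschitz function $\chi$, set
$$
\chi^\flat=\chi+\sum_j\theta_j\,(\chi(x_j)-\chi).
$$
This function is compactly supported and Lipschitz. It is constant on each trap and equals $\chi$ outside $\bigcup B_j$. On $B_j$ it satisfies $|\nabla\chi^\flat|\le3\|\nabla\chi\|_{L^\infty(B_j)}$. Testing the equation with $(\chi^\flat)^2f$ and using Young's inequality gives
$$
\int(\chi^\flat)^2\big(|\nabla f|^2+2f^2\big)d\omega
\le4\int|\nabla\chi^\flat|^2f^2d\omega
=4\int|\nabla\chi^\flat|^2f^2d\mu. \tag{9}
$$

Given $x$, take $\chi=1$ on $B(x,\ell(x)/2)$ and $\chi=0$ outside $B(x,3\ell(x)/4)$, with $|\nabla\chi|\le4/\ell(x)$. Each $B_j$ meeting $B(x,\ell(x))$ has diameter less than $\ell(x)/4$. So (9) gives
$$
\int_{B(x,\ell(x)/4)}|\nabla f|^2d\omega\le C\ell(x)^{-2}\int_{B(x,\ell(x))}f^2d\mu .
$$
The covering fact, applied to the radius function $\ell/12$, now yields
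$$
\int\ell^s|\nabla f|^2d\omega\le C_s\int\ell^{s-2}f^2d\mu,\qquad s\ge0. \tag{10}
$$

*Step 2: $\int\rho f^2d\mu<\infty$.* Testing the equation with $\zeta_j$ gives $J_j(f)=-\int\zeta_jf\,d\omega$. By (4), $J_j(f)^2\le C\kappa_j\|f\|_j^2$. Thus (7) improves to
$$
\int_{D_j}\rho f^2d\mu\le C\big(\|f\|_j^2+\eta_j^2\|\nabla f\|_j^2\big).
$$
Put $I(s)=\int\ell^s\rho f^2d\mu$ for $s\ge0$. Multiply by $\ell(x_j)^s$, sum, and use (10):
$$
I(s)\le C_s\Big(\int f^2d\omega+\int\ell^{s+2\beta-2}f^2d\mu\Big).
$$
If $\beta=1$, this gives $I(0)<\infty$, since $\mu\le\omega$. If $\inf\rho\ell^2>0$, it shows that $I(s+2\beta)<\infty$ implies $I(s)<\infty$. Since $I(s)<\infty$ for $s\ge2$, finitely many steps again give $I(0)<\infty$.

*Step 3.* As $\rho g$ is complete, there are compactly supported Lipschitz functions $\chi_k\to1$ with $0\le\chi_k\le1$ and $|\nabla\chi_k|^2\le\rho/k^2$. Then $\chi_k^\flat\to1$ pointwise. Because $\rho$ is slow, $|\nabla\chi_k^\flat|^2\le C\rho/k^2$. By (9),
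$$
\int(\chi_k^\flat)^2f^2d\omega\le CI(0)/k^2 .
$$
Hence $f=0$. ∎

### 3.4. A repulsive potential destroys the confinement

**Proposition 8.** *Let $u>0$ and $Q\ge1$ be smooth and slow, with $Q\ell^2$ bounded. Assume that*
$$
\int\Big(1+\rho\ell^{2\beta}+\frac\rho Q\Big)u^2d\mu<\infty,\qquad\int\rho u^2d\mu=\infty. \tag{11}
$$
*Assume also that $\Lambda(\varphi)=\int\big(\langle\nabla u,\nabla\varphi\rangle+(\rho+Q)u\varphi\big)d\mu$ satisfies*
$$
\Lambda(\varphi)^2\le C\int\big(|\nabla\varphi|^2+\rho\varphi^2\big)d\mu,\qquad\varphi\in C_c^\infty(M). \tag{12}
$$
*Then $-\Delta_\omega+Q$ is not e.s.a. in $L^2(\omega)$.*

*Proof.* Put $\zeta=\sum_j\zeta_j$, $f_0=(1-\zeta)u$, and
$$
\mathcal E(f,\varphi)=\int\big(\langle\nabla f,\nabla\varphi\rangle+Qf\varphi\big)d\omega .
$$
Since $f_0$ vanishes on the traps, $f_0\in L^2(\omega)$, and $\omega$ may be replaced by $\mu$ in $\mathcal E(f_0,\varphi)$. Expanding gives $\mathcal E(f_0,\varphi)=\Lambda(\varphi)-\sum_jT_j$ for $\varphi\in C_c^\infty(M)$, where
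$$
\begin{aligned}
T_j={}&\bar u_j\big(J_j(\varphi)+\kappa_j\bar\varphi_j\big)
+\int(u-\bar u_j)\langle\nabla\zeta_j,\nabla\varphi\rangle\,d\mu\\
&+\int_{D_j}\rho\,(u-\bar u_j)(\varphi-\bar\varphi_j)\,d\mu
+\int\zeta_j\big(\langle\nabla u,\nabla\varphi\rangle+Qu\varphi\big)d\mu .
\end{aligned}
$$
On $B_j^*$, the hypotheses give $u\asymp\bar u_j$, $Q\asymp Q(x_j)$, and
$$
|u-\bar u_j|+R_j|\nabla u|\le C\eta_j\bar u_j,\qquad R_jQ^{1/2}\le C\eta_j .
$$
Estimate the first term of $T_j$ by (6), the third by (5), and the other two by (4). The result is
$$
|T_j|\le C\bar u_j\sqrt{\kappa_j}\,\big(\eta_j+Q(x_j)^{-1/2}\big)\big(\|\nabla\varphi\|_j+\|Q^{1/2}\varphi\|_j\big).
$$
By (11),
$$
\sum_j\bar u_j^2\kappa_j\big(\eta_j^2+Q(x_j)^{-1}\big)<\infty. \tag{13}
$$
Cauchy–Schwarz and bounded overlap give $\sum_j|T_j|\le C\mathcal E(\varphi,\varphi)^{1/2}$. By (12) and (8), $|\Lambda(\varphi)|$ obeys the same bound.

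The Riesz theorem now provides $v$ in the $\mathcal E$-closure of $C_c^\infty(M)$ with $\mathcal E(v,\varphi)=\mathcal E(f_0,\varphi)$ for all test functions $\varphi$. Thus $f=f_0-v$ lies in $L^2(\omega)$ and solves $(-\Delta_\omega+Q)f=0$.

It remains to show that $f\ne0$. By (8), $v\in L^2(\rho\mu)$. By (4) and (13),
$$
\int\rho\,\zeta^2u^2d\mu\le C\sum_j\eta_j^2\kappa_j\bar u_j^2<\infty .
$$
But $u\notin L^2(\rho\mu)$ by (11). Hence $f=u-\zeta u-v\ne0$. ∎

## 4. The counterexamples

### 4.1. Proof of Theorem 2

Suppose $\alpha>2$, or $\alpha=2$ and $Z\ge1$. Then $Z|x|^{-\alpha}\ge|x|^{-2}-C$. By Lemma 5(b), $H_V+Z|x|^{-\alpha}$ is e.s.a. whenever $V$ is smooth and $H_V\ge0$. So statement 1 implies statement 2.

For the converse, take $M=\mathbb R^n\setminus\{0\}$ and
$$
d\mu=|x|^{2-n}dx,\qquad\rho=1+\lambda|x|^{-2},\qquad Q=1+Z|x|^{-\alpha},\qquad\ell=a_n\min\{1,|x|\}.
$$
Here $a_n>0$ is small enough that $\ell$ is a scale. Let $u>0$ be smooth, equal to $|x|^{-\gamma}$ for $|x|\le1$ and to $e^{-|x|}$ for $|x|\ge2$. Choose the parameters as follows.

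* If $\alpha<2$, take any $\beta\in(0,1]$, then $0<\gamma<\min\{\beta,\alpha/2,2-\alpha\}$ and $\lambda=\gamma^2$.
* If $\alpha=2$ and $Z<1$, take $\beta=1$, $\sqrt Z<\gamma<1$ and $\lambda=\gamma^2-Z$.

The functions $\rho,Q,u$ are slow, $\rho\asymp\ell^{-2}$, and $Q\ell^2$ is bounded. The metric $\rho\,dx^2$ is complete. By Proposition 7, $-\Delta_\omega$ is e.s.a.

We check the hypotheses of Proposition 8. All the integrals converge at infinity. On radial functions, $\mu$ is a constant multiple of $r\,dr$. Near zero, the four integrands in (11) are therefore comparable to
$$
r^{1-2\gamma},\qquad r^{2\beta-2\gamma-1},\qquad r^{\alpha-2\gamma-1},\qquad r^{-2\gamma-1}.
$$
The first three are integrable and the last is not, as required.

Put $G=(-\Delta_\mu+\rho+Q)u$, so that $\Lambda(\varphi)=\int G\varphi\,d\mu$. Near zero, $\Delta_\mu u=u''+u'/r=\gamma^2r^{-2}u$. Hence, near zero, $G=(2+Zr^{-\alpha})u$ in the first case and $G=2u$ in the second. In both cases $\int G^2\rho^{-1}d\mu<\infty$; the first uses $\gamma<2-\alpha$. This gives (12).

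So $-\Delta_\omega+Q$ is not e.s.a. The potential (1), with $h=|x|^{1-n/2}p^{1/2}$, has the required properties. When $\alpha<2$, it does not depend on $Z$.

Finally, let $\alpha<2$ and $n\ge3$. Then $r_j^{n-2}\asymp c_j\asymp\eta_j^2R_j^{n-2}$, so $r_j\ge C^{-1}\eta_j^2R_j$ and $A_j\asymp r_j^{-2}$. Consequently
$$
\eta_j^2r_j\ge C^{-1}\ell(x_j)^{1+5\beta},\qquad0\le\log A_j\le C\big(1+|\log\ell(x_j)|\big).
$$
By (1) and (3),
$$
|V|\le C\ell^{-2-10\beta}(1+|\log\ell|)^2\le C\ell^{-2-11\beta}.
$$
Choosing $11\beta\le\tau$ gives the stated bound. ∎

### 4.2. Failure of (J) on $\mathbb R^n$ for $n\ge5$

Apply Theorem 2 with $\alpha=Z=1$ and $\tau=1/4$. Since $n\ge5$, both $V$ and $W=V+|x|^{-1}$ belong to $L^2_{\rm loc}(\mathbb R^n)$.

Let $\theta\in C_c^\infty(\mathbb R^n)$ equal $1$ near zero. For $\varphi\in C_c^\infty(\mathbb R^n)$, the functions $(1-\theta(x/s))\varphi$ converge to $\varphi$ boundedly almost everywhere as $s\to0$. Since $n\ge5$, they also converge in $H^2$. Therefore $-\Delta+V$ has the same closure on $C_c^\infty(\mathbb R^n)$ as on $C_c^\infty(\mathbb R^n\setminus\{0\})$, and so does $-\Delta+W$. Thus $V,W$ violate (J) on $\mathbb R^n$. ∎

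### 4.3. Proof of Theorem 3

If $M$ is complete, apply Lemma 5(a). Suppose $M$ is incomplete. We construct data for Propositions 7 and 8.

*An escaping geodesic.* Fix $o\in M$, and let $R_0<\infty$ be the supremum of the radii of relatively compact balls centered at $o$. The ball $B(o,R_0)$ is not relatively compact, since otherwise a slightly larger ball would be. So it contains a sequence with no convergent subsequence, whose distances from $o$ necessarily tend to $R_0$.

Join these points to $o$ by minimizing geodesics, and pass to a limit of their initial directions. The limiting geodesic is defined and minimizing on $[0,R_0)$. It cannot extend to $R_0$, since then a subsequence of the points would converge. Hence it leaves every compact set. Reversing its final part gives an embedded unit-speed geodesic $\Gamma:(0,2L)\to M$, with $2L\le1$, that leaves every compact set as $t\to0$.

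*A thin tube.* Take Fermi coordinates $(t,y)$, $y\in\mathbb R^{n-1}$, on a neighborhood of $\Gamma$. Along $\Gamma$ the metric is $dt^2+dy^2$. Hence there is a positive continuous function $a_0$ on $(0,L]$ such that $\{|y|\le a_0(t)\}$ lies in the chart and, on this set,
$$
|\nabla t-\partial_t|\le t,\qquad\big||\nabla t|^2-1\big|\le t^2,\qquad|z\cdot\partial_y|\le2|z|\quad(z\in\mathbb R^{n-1}).
$$
Let $a(t)$ be the integral from $0$ to $t$ of a smooth positive function smaller than $s\mapsto\min\{s,\min_{[s,L]}a_0\}$. Then $0<a\le a_0$, $0<a'\le t$, and $a(t)\to0$ as $t\to0$. The tube
$$
T=\{0<t\le L,\ |y|\le a(t)\}
$$
is therefore closed in $M$, and $-\log t$ is proper on it.

*The data.* By a partition of unity, choose a smooth proper function $\sigma:M\to[0,\infty)$ equal to $-\log t$ near $T$. Put
$$
u=e^{\sigma/2},\qquad\rho=Q=1+\tfrac18|\nabla\sigma|^2 .
$$
The metric $\rho g$ is complete, because the proper function $\sigma$ is Lipschitz for it. On $T$,
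$$
u=t^{-1/2},\qquad\rho+Q=\frac1{4t^2}+O(1). \tag{14}
$$

Let $\psi\ge0$ be smooth with integral one and compact support in the unit ball of $\mathbb R^{n-1}$. Let $\chi:(0,L]\to[0,1]$ be smooth, equal to $1$ near $0$ and to $0$ near $L$. On $T$, define
$$
d\nu=a(t)^{1-n}\psi\big(y/a(t)\big)\,dt\,dy,\qquad\mu_0=t\chi(t)\,\nu .
$$
Extended by zero, $\mu_0$ has a smooth nonnegative density on $M$. Choose a smooth positive measure $\mu_1$ on $M$ so small that $\int(|\nabla u|^2+\rho u^2)\,d\mu_1<\infty$, and put $\mu=\mu_0+\mu_1$. Take $\beta=1$ and a scale for which $u,\rho$ are slow and $\rho\ell^2$ is bounded.

*Verification.* By (14), $\int u^2d\mu<\infty$ and $\int\rho u^2d\mu=\infty$. Since $\beta=1$ and $Q=\rho$, this gives (11).

The contribution of $\mu_1$ to $\Lambda$ satisfies (12) by Cauchy–Schwarz. For $\mu_0$, consider $Y=\partial_t+(a'/a)\,y\cdot\partial_y$. On $T$ we have $|Y-\nabla t|\le3t$. In the coordinates $(t,z)$ with $z=y/a(t)$, we have $Y=\partial_t$ and $d\nu=\psi(z)\,dt\,dz$. Integration by parts gives
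$$
\begin{aligned}
\int\langle\nabla u,\nabla\varphi\rangle\,d\mu_0
&=-\frac12\int t^{-1/2}\chi\,Y\varphi\,d\nu+O\Big(\int u|\nabla\varphi|\,d\mu_0\Big)\\
&=-\int\frac{u\varphi}{4t^2}\,d\mu_0+\frac12\int t^{-1/2}\chi'\varphi\,d\nu+O\Big(\int u|\nabla\varphi|\,d\mu_0\Big).
\end{aligned}
$$
By (14), the first term cancels $\int(\rho+Q)u\varphi\,d\mu_0$ up to $O(\int u|\varphi|\,d\mu_0)$. The second term integrates $\varphi$ against a bounded, compactly supported density. Since $u\in L^2(\mu)$, (12) follows.

Thus $-\Delta_\omega$ is e.s.a. and $-\Delta_\omega+Q$ is not. With $V$ given by (1), the smooth potentials $V$ and $W=V+Q$ violate (J). ∎

### 4.4. Failure of (J) on proper open subsets

Let $\Omega\subsetneq\mathbb R^n$ with $n\ge2$. Every component of $\Omega$ is incomplete. On one component use the potentials from §4.3. On all the others, let $V=W$ be a smooth function that is at least $1+\delta^{-2}$. By Lemma 5(b) and the direct sum decomposition, $H_V$ is nonnegative and e.s.a., while $H_W$ is not e.s.a. ∎

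### 4.5. Proof of Corollary 4

Use §4.1 with $n=2$ and $\alpha=Z=1$. Then $\omega=p\,dx$ with $p\ge1$. Give $N=(\mathbb R^2\setminus\{0\})\times S^1\times\mathbb T^{d-3}$ the metric $dx^2+p(x)^2d\theta^2+dz^2$. Its volume is $d\omega\,d\theta\,dz$, and
$$
\Delta_N=\Delta_\omega+p^{-2}\partial_\theta^2+\Delta_z .
$$
On each Fourier mode in $(\theta,z)$, the operator $-\Delta_N$ is $-\Delta_\omega$ plus a bounded nonnegative potential, so it is e.s.a. Hence all Fourier coefficients of an $L^2$ solution of $\Delta_Nw=w$ vanish, and $\Delta_N$ is e.s.a.

The function $f$ from Proposition 8 lifts to a nonzero smooth $L^2(N)$ solution of $\Delta_Nf=Qf$, with $Q\ge1$. By Kato's inequality, $(-\Delta_N+1)(-|f|)\ge0$. So $N$ is not $L^2$-positivity preserving. ∎

## 5. The cases in which (J) holds

To finish Theorem 1, assume that $V\le W$ and that $H_V\ge1$ is e.s.a. This normalization only adds a constant to both potentials.

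### 5.1. Dimension one

It suffices to treat an interval $(a,b)$. By Weyl's criterion [RS, Theorem X.7], essential self-adjointness is equivalent to the limit-point case at both ends.

For $c\in(a,b)$, let $y_V$ and $y_W$ solve $y''=Vy$ and $y''=Wy$ with $y(c)=0$, $y'(c)=1$. Both are positive on $(c,b)$, because $H_W\ge H_V\ge1$. The identity $(y_W'y_V-y_Wy_V')'=(W-V)y_Vy_W$ shows that $y_V\le y_W$ there.

If $W$ were limit circle at $b$, then $y_V$ would be in $L^2$ near $b$. Two choices of $c$ give independent solutions, so $V$ would also be limit circle at $b$, a contradiction. The endpoint $a$ is treated in the same way. ∎

### 5.2. The whole space for $2\le n\le4$

Let $u\in L^2(\mathbb R^n)$ solve $\Delta u=Wu$. It suffices to prove
$$
u\in L^4_{\rm loc}. \tag{15}
$$
Indeed, then $\Delta u\in L^{4/3}_{\rm loc}\subset H^{-1}_{\rm loc}$. So $u\in H^1_{\rm loc}$, and Lemma 5(a) gives $u=0$.

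For $n=2,3$, the inclusion $\Delta u\in L^1_{\rm loc}$ gives $u\in L^{12/5}_{\rm loc}$. Then $Wu\in L^{12/11}_{\rm loc}$, and so $u\in W^{2,12/11}_{\rm loc}\subset L^4_{\rm loc}$.

For $n=4$ this bootstrap gains nothing, and we use the essential self-adjointness of $H_V$.

### 5.3. Proof of (15) in dimension four

Write $\mathcal L=-\Delta+V$ and $v=|u|$. Kato's inequality [Kat] says that $\Delta|u|\ge(\operatorname{sgn}u)\Delta u$ when $u,\Delta u\in L^1_{\rm loc}$. Hence $\Delta v\ge Wv\ge Vv$. By mollification,
$$
\int v\,\mathcal L\phi\le0\quad\text{for all compactly supported }\phi\in H^2\cap L^\infty\text{ with }\phi\ge0. \tag{16}
$$
Essential self-adjointness supplies approximating test functions, but they need not be nonnegative. The main task is to make them nonnegative without losing convergence in the graph norm.

Every point is the center of a ball $B$ with $\|V\|_{L^2(B)}\le\varepsilon_0$, where $\varepsilon_0$ is a sufficiently small absolute constant. Fix such a ball. By Sobolev's inequality,
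$$
\int\big(|\nabla\varphi|^2+V\varphi^2\big)\ge\tfrac12\|\nabla\varphi\|_2^2,\qquad\varphi\in H_0^1(B). \tag{17}
$$
For $\xi\in C_c^\infty(B)$ and $\varphi\in C_c^\infty(\mathbb R^4)$, it follows that $\frac12\|\nabla(\xi\varphi)\|_2^2\le\int\xi^2\varphi\,\mathcal L\varphi+\|\varphi\nabla\xi\|_2^2$. Using this also with a larger cutoff, we obtain
$$
\|\xi\varphi\|_{H^1}+\|\mathcal L(\xi\varphi)\|_2\le C_\xi\big(\|\varphi\|_2+\|\mathcal L\varphi\|_2\big). \tag{18}
$$

*Step 1: $V$ is locally an effective potential.* The operator $\nabla\Delta^{-1}$ is bounded from $L^2(\mathbb R^4)$ to $L^4(\mathbb R^4)$. So the map
$$
E\mapsto\nabla\Delta^{-1}\big(V1_B-|E|^2\big)
$$
is a contraction on a ball of radius $C\varepsilon_0$ in $L^4$. Its fixed point $E$ is curl-free, has $\nabla E\in L^2$, and satisfies $\operatorname{div}E+|E|^2=V$ on $B$.

Write $E=\nabla a$ and $h=e^a$. Since $a\in W^{1,4}_{\rm loc}$, Trudinger's inequality gives $h\in L^q_{\rm loc}$ for every finite $q$. Hence $h\in H^1(B)\cap W^{2,1}(B)$, with $\nabla h=hE$ and $\Delta h=Vh$. The function $k=1+h$ therefore satisfies
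$$
k\ge1,\qquad\nabla k=(k-1)E,\qquad\mathcal Lk=V\quad\text{on }B.
$$

*Step 2: an $L^4$ estimate.* We claim that
$$
\|\nabla\varphi-\varphi E\|_4\le C\|\mathcal L\varphi\|_2,\qquad\varphi\in C_c^\infty(B). \tag{19}
$$
The field $X=\nabla\varphi-\varphi E$ is compactly supported and lies in $H^1$. Direct computation gives
$$
\operatorname{div}X=-\mathcal L\varphi-E\cdot X,\qquad
\partial_iX_l-\partial_lX_i=E_iX_l-E_lX_i .
$$
By Plancherel's theorem and Sobolev's inequality,
$$
\|X\|_4\le C\|\nabla X\|_2\le C\|\mathcal L\varphi\|_2+C\|E\|_4\|X\|_4 .
$$
The last term is absorbed because $\varepsilon_0$ is small. This proves (19).

*Step 3: nonnegative approximation.* Fix $0\le\chi\in C_c^\infty(B)$. Choose $\xi\in C_c^\infty(B)$ equal to $1$ on an open neighborhood $U$ of $\operatorname{supp}\chi$.

Let $w\ge0$ be bounded on $B$, with $\|w\|_{4/3}\le1$. By (17), there is $\psi_*\in H_0^1(B)$ with $\mathcal L\psi_*=w$ and $\|\psi_*\|_{H^1}\le C$. Testing with its negative part shows that $\psi_*\ge0$. Put $\psi=\psi_*+k$. Then
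$$
\psi\ge k,\qquad\mathcal L\psi=w+V,\qquad\|\psi\|_{H^1(B)}\le C,
$$
with $C$ independent of $w$.

Since $\mathcal L(\xi\psi)\in L^2$, we have $\xi\psi\in D(H_V^*)=D(\overline{H_V})$. This is where essential self-adjointness is used. Choose $\varphi_j\in C_c^\infty(\mathbb R^4)$ converging to $\xi\psi$ in the graph norm and almost everywhere. By (18), $\varphi_j\to\psi$ in $H^1(U)$. By (18) and (19), the fields $X^{(j)}=\nabla\varphi_j-\varphi_jE$ converge in $L^4(U)$.

Choose a smooth $\Phi$ with $0\le\Phi(t)\le|t|$, such that $\Phi(t)=0$ for $t\le0$ and $\Phi(t)=t$ for $t\ge\frac12$. Both $\Phi''$ and $\Theta(t)=\Phi(t)-t\Phi'(t)$ are bounded and supported in $[0,\frac12]$. On $U$, set
$$
t_j=\varphi_j/k,\qquad\psi_j=k\,\Phi(t_j).
$$
Then $0\le\psi_j\le|\varphi_j|$, and $k\nabla t_j=X^{(j)}+t_jE$. The function $(s,k)\mapsto k\Phi(s/k)$ has bounded first and second derivatives on $\{k\ge1\}$. The chain rule therefore applies and gives
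$$
\begin{aligned}
\nabla\psi_j&=\Phi'(t_j)\nabla\varphi_j+\Theta(t_j)\nabla k,\\
\mathcal L\psi_j&=\Phi'(t_j)\mathcal L\varphi_j+\Theta(t_j)V-k^{-1}\Phi''(t_j)\,|X^{(j)}+t_jE|^2 .
\end{aligned}
$$
Almost everywhere on $U$ we have $t_j\to\psi/k\ge1$. Hence $\Phi'(t_j)\to1$ and $\Theta(t_j)\to0$ boundedly. The last term is bounded in absolute value by
$$
C\,1_{\{0\le t_j\le1/2\}}\big(|X^{(j)}|^2+|E|^2\big).
$$
This tends to zero in $L^2(U)$, because $X^{(j)}$ converges in $L^4(U)$ and $E\in L^4$. We conclude that $\psi_j\to\psi$ in $H^1(U)$ and $\mathcal L\psi_j\to\mathcal L\psi$ in $L^2(U)$.

*Step 4: duality.* The function $\chi\psi_j$ is nonnegative, bounded and compactly supported. Its Laplacian is in $L^2$, because $\mathcal L\psi_j$ and $V\psi_j$ are in $L^2(U)$. So it lies in $H^2$, and (16) applies to it. Passing to the limit gives $\int v\,\mathcal L(\chi\psi)\le0$, that is,
$$
\int\chi vw\le\int v\,\big(2\nabla\chi\cdot\nabla\psi+\psi\Delta\chi-\chi V\big)\le C\|v\|_2 .
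$$
The constant does not depend on $w$. By duality, $\chi v\in L^4$. This proves (15).

Together with §§4.2, 4.4, 5.1 and 5.2, this completes the proof of Theorem 1. ∎

## References

[BLV] A. Bisterzo, S. Lincastri, G. Veronelli, *$L^p$-Liouville properties and realizations of Schrödinger operators on incomplete Riemannian manifolds*, arXiv:2610.29514.

[BMS] M. Braverman, O. Milatovic, M. Shubin, *Essential self-adjointness of Schrödinger-type operators on manifolds*, Russian Math. Surveys 57 (2002), 641–692.

[CM] D. Cioranescu, F. Murat, *Un terme étrange venu d'ailleurs*, in Nonlinear Partial Differential Equations and Their Applications, Collège de France Seminar II, Pitman, 1982.

[Cy] H. L. Cycon, *On the stability of selfadjointness of Schrödinger operators under positive perturbations*, Proc. Roy. Soc. Edinburgh Sect. A 86 (1980).

[Kap] T. Kappeler, *Positive perturbations of self-adjoint Schrödinger operators*, Proc. Roy. Soc. Edinburgh Sect. A 99 (1985), 241–248.

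[Kat] T. Kato, *Schrödinger operators with singular potentials*, Israel J. Math. 13 (1972), 135–148.

[Ku] H. Kurss, *A limit-point criterion for nonoscillatory Sturm–Liouville differential operators*, Proc. Amer. Math. Soc. 18 (1967), 445–449.

[MK] V. A. Marchenko, E. Ya. Khruslov, *Homogenization of Partial Differential Equations*, Birkhäuser, 2006.

[Mi] O. Milatovic, *On two properties of positively perturbed discrete Schrödinger operators*, arXiv:2503.10867.

[NN] G. Nenciu, I. Nenciu, *On confining potentials and essential self-adjointness for Schrödinger operators on bounded domains in $\mathbb R^n$*, Ann. Henri Poincaré 10 (2009), 377–394.

[PRS] D. Prandi, L. Rizzi, M. Seri, *Quantum confinement on non-complete Riemannian manifolds*, J. Spectr. Theory 8 (2018), 1221–1280; arXiv:1609.01724.

[RS] M. Reed, B. Simon, *Methods of Modern Mathematical Physics II: Fourier Analysis, Self-Adjointness*, Academic Press, 1975.

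[Sd] C. G. Simader, *Essential self-adjointness of Schrödinger operators bounded from below*, Math. Z. 159 (1978), 47–50.

[S1] B. Simon, *Essential self-adjointness of Schrödinger operators with singular potentials*, Arch. Rational Mech. Anal. 52 (1973), 44–48.

[S2] B. Simon, *Tosio Kato's work on non-relativistic quantum mechanics*, arXiv:1711.00528, §20.

[Wi] E. Wienholtz, *Halbbeschränkte partielle Differentialoperatoren zweiter Ordnung vom elliptischen Typus*, Math. Ann. 135 (1958), 50–80.
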